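\documentclass[a4paper,11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}

\title[Plancherel formula for the Hubbard model]
{Plancherel formula and asymptotic completeness for the Hubbard model on the infinite chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B23, 81U10, 43A90}
\keywords{Hubbard model, Bethe ansatz, $k$-$\Lambda$ string, $c$-function, residue calculus}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bsm}{{\boldsymbol m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
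\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\begin{document}
\begin{abstract}
We prove an explicit inversion formula and the Plancherel theorem for the Hubbard Hamiltonian on $\bbZ$, for any finite number of electrons and any nonzero real coupling. They show that the scattering states of electrons and $k$-$\Lambda$ strings form a complete orthogonal system. We also prove asymptotic completeness and absolute continuity of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The one-dimensional Hubbard model was solved by Lieb and Wu \cite{LW} by means of the Bethe ansatz. Much of its later theory rests on the string hypothesis of Takahashi \cite{T}, according to which non-real momenta occur only in certain patterns of even length, the $k$-$\Lambda$ strings (cf.\ \cite{EFGKK}). The count of Bethe states in \cite{EKS}, for instance, assumes this hypothesis, and its treatment of bound states was questioned in \cite{BA}. For finitely many electrons on the infinite chain the hypothesis becomes a precise problem of harmonic analysis: to show that the Bethe wave functions built from real momenta and $k$-$\Lambda$ strings give the whole spectral decomposition, and to find the Plancherel measure.

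The corresponding problem was solved for the Heisenberg chain by Babbitt and Thomas \cite{BT}. There are similar results for the XXZ chain, the delta Bose gas, and several stochastic particle systems (cf.\ \cite{BG,HO,BCPS}). For the Hubbard model, Murakami and G\"ohmann \cite{MG} construct operators creating the strings on the infinite chain, compute their scattering, and raise the question of completeness \cite[\S 6.2]{MG}. Recently Ishiyama, Fujimoto, and Sasamoto \cite{IFS} expressed the propagator for any number of electrons as a multiple contour integral. Their formula avoids the string hypothesis, and it is not a spectral resolution. To our knowledge the completeness of the string states has remained open.

In this paper we solve this problem. We prove that the Hubbard Hamiltonian with coupling $U>0$ on the Fock space over $\bbZ$ is unitarily equivalent, by an explicit transform, to the Hamiltonian of free fermions of spin $\frac12$ with energy $2\cos p$ together with free bosons of species $m=1,2,\dots$ with energies
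\begin{equation}\label{eq:disp}
E_m(p)=\sqrt{m^2U^2+8-8(-1)^m\cos p}.
\end{equation}
The boson of species $m$ is the $k$-$\Lambda$ string of $2m$ electrons. The inverse transform is the wave operator, so scattering is asymptotically complete. The case $U<0$ follows by a change of sign. We make no claim about finite rings or positive density.

Our method is the one by which Oda and Shimeno \cite{OS} obtain spherical inversion for a small $K$-type on $G_2$. They compute the $c$-function as a product of rank one factors and shift a distant contour to the unitary one. Further singularities met along a singular line cancel, and the remaining residues combine into a spherical function times a positive density. The use of such contour shifts for the Bethe ansatz goes back to \cite{HO}. Two features of the Hubbard model require new arguments. The $c$-function is matrix valued. Moreover, it is a function of the rapidities $z-z^{-1}$, whereas the plane waves are functions of $z$, and a string occupies both sheets of this double covering. We therefore shift contours twice. The first shift binds electrons into pairs. Then one member of each pair is carried to the other sheet, and the residues met on the way cancel by a parity argument. The second shift binds pairs into strings.

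Section~2 introduces the $c$-function, the Bethe wave functions, and the strings. Most of it is known, and we give short proofs to fix the normalizations. Section~3 contains the residue calculus, which leads to the inversion formula (Theorem~\ref{thm:inv}). In Section~4 we prove the Plancherel theorem and asymptotic completeness (Theorem~\ref{thm:main}) and determine the spectrum and the bound states (Corollary~\ref{cor:main}).

\section{Bethe wave functions}

\subsection{Notation}
We write $\bbN=\{0,1,2,\dots\}$, $\ii=\sqrt{-1}$, and $\bbT$ for the unit circle. Fix the number $N\geq1$ of electrons. The symmetric group $W=\mathfrak S_N$, with simple transpositions $s_j$, acts on $N$-tuples by $(wx)_j=x_{w^{-1}(j)}$. Let $\pi$ be the representation of $W$ on $V=(\bbC^2)^{\otimes N}$ in which $-\pi(s_j)$ interchanges the factors $j$ and $j+1$. Let $\sigma\in\bbC^2\otimes\bbC^2$ be an antisymmetric unit vector. A vector is fixed by $\pi(s_j)$ if and only if it has the factor $\sigma$ in the places $j,j+1$. Since $\bigwedge^3\bbC^2=0$, we have
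\begin{equation}\label{eq:pauli}
\sum_{w\in\langle s_j,s_{j+1}\rangle}\pi(w)=0.
\end{equation}

Put $X_N=\{x\in\bbZ^N\mid x_1\leq\dots\leq x_N\}$ and let $W_x$ be the stabilizer of $x$. We call $f:\bbZ^N\to V$ equivariant if $f(wx)=\pi(w)f(x)$ for all $w\in W$. The $N$-electron space $\cH_N$ consists of the equivariant functions with
\[
\|f\|^2=\frac1{N!}\sum_{x\in\bbZ^N}|f(x)|^2=\sum_{x\in X_N}\frac{|f(x)|^2}{\#W_x}<\infty .
\]
The Hubbard Hamiltonian is the bounded self-adjoint operator
\[
Hf(x)=\sum_{j=1}^N\bigl(f(x+e_j)+f(x-e_j)\bigr)+U\,\#\{i<j\mid x_i=x_j\}\,f(x),
\]
where $e_1,\dots,e_N$ is the standard basis. Put $\langle x\rangle=x_1+\dots+x_N$. Conjugation by $(-1)^{\langle x\rangle}$ changes the sign of the first sum. Hence that sign is immaterial, and $H$ with coupling $-U$ is equivalent to $-H$ with coupling $U$. From now on $U>0$.

For $z\in\bbC^\times$ put $\lambda(z)=z-z^{-1}$, $\varepsilon(z)=z+z^{-1}$, and $z^\dagger=1/\bar z$. We call $\lambda(z)$ the rapidity of $z$. We have $dz/z=d\lambda/\varepsilon(z)$. The circle $\bbT$ is mapped onto the slit $I=[-2\ii,2\ii]$. Each $\lambda\notin I$ has two preimages $z_+(\lambda)$ and $z_-(\lambda)=-1/z_+(\lambda)$, where $|z_+(\lambda)|>1$. Put $r=z_+-z_-$. Then
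\begin{equation}\label{eq:real}
\varepsilon(z_\pm(\lambda))=\pm r(\lambda),\qquad
z_\pm(\lambda)^\dagger=z_\mp(-\bar\lambda),\qquad
r(-\bar\lambda)=-\overline{r(\lambda)}.
\end{equation}
For $z\in(\bbC^\times)^N$ we write $\lambda_j=\lambda(z_j)$, $\lambda=(\lambda_1,\dots,\lambda_N)$, and $z^x=\prod_jz_j^{x_j}$.

\subsection{The $c$-function}
The rank one factor is Yang's operator (\cite{Y})
\[
Y_j(t)=\frac{t\,\pi(s_j)-U}{t+U}.
\]
It satisfies $Y_j(t)Y_j(-t)=1$ and
\[
Y_j(t)Y_{j+1}(t+t')Y_j(t')=Y_{j+1}(t')Y_j(t+t')Y_{j+1}(t),
\]
and $Y_i$ commutes with $Y_j$ if $|i-j|>1$. Hence there are unique $\operatorname{End}V$-valued rational functions $c_w$ $(w\in W)$ with $c_e=1$ and
\begin{equation}\label{eq:prod}
c_{s_j}(\lambda)=Y_j(\lambda_j-\lambda_{j+1}),\qquad c_{vw}(\lambda)=c_v(w\lambda)\,c_w(\lambda).
\end{equation}
A reduced expression of $w$ gives $c_w(\lambda)$ as a product with one factor of the form $Y_k(\lambda_i-\lambda_j)$ for each $i<j$ with $w(i)>w(j)$. So all $c_w$ are regular at $\lambda$ if $\lambda_i-\lambda_j\neq-U$ for all $i<j$. Since $Y_j(0)=-1$ and $Y_j(U)=\frac12(\pi(s_j)-1)$, at such a point we have
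\begin{align}
&c_{ws_j}(\lambda)=-c_w(\lambda)&&\text{if }\lambda_j=\lambda_{j+1},\label{eq:wall}\\
&c_w(\lambda)(1+\pi(s_j))=0&&\text{if }\lambda_j=\lambda_{j+1}+U\text{ and }w(j)>w(j+1).\label{eq:kill}
\end{align}

\begin{lem}\label{lem:fusion}
If $\lambda_j=\lambda_{j+1}+U$ and $\pi(s_j)u=u$, then
\[
c_{s_js_{j+1}}(\lambda)u=\frac{\lambda_{j+1}-\lambda_{j+2}}{\lambda_j-\lambda_{j+2}}\,\pi(s_js_{j+1})u
\]
for generic $\lambda_{j+2}$.
\end{lem}
\begin{proof}
Take $j=1$, omit $\pi$, and put $t=\lambda_2-\lambda_3$. By \eqref{eq:pauli}, $u+s_2u=-s_1s_2u$. Hence
\[
((t+U)s_1-U)(ts_2-U)u=t(t+U)s_1s_2u-Ut(u+s_2u)=t(t+2U)s_1s_2u.
\]
Divide by $(t+2U)(t+U)$.
\end{proof}

\subsection{Eigenfunctions}
Define
\[
\Psi_z(x)=\sum_{w\in W}(wz)^x\,c_w(\lambda),\qquad
\widetilde\Psi_z(x)=\sum_{w\in W}(wz)^{-x}\,c_w(\lambda)^{-1}.
\]
From \eqref{eq:prod} and $c_w(\lambda)^*=c_w(-\bar\lambda)^{-1}$ we get, for $v\in W$,
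\begin{equation}\label{eq:fe}
\Psi_z=\Psi_{vz}\,c_v(\lambda),\qquad
\widetilde\Psi_z=c_v(\lambda)^{-1}\widetilde\Psi_{vz},\qquad
\Psi_z(x)^*=\widetilde\Psi_{z^\dagger}(x).
\end{equation}
In particular,
\begin{equation}\label{eq:skew}
\Psi_{s_jz}=-\Psi_z,\quad \widetilde\Psi_{s_jz}=-\widetilde\Psi_z\qquad\text{if }\lambda_j=\lambda_{j+1}.
\end{equation}

\begin{lem}[\cite{LW}]\label{lem:eigen}
Suppose all $c_w$ are regular at $\lambda$, and let $u\in V$. The restriction of $\Psi_z(\cdot)u$ to $X_N$ extends to an equivariant function $f$, and $Hf=\sum_j\varepsilon(z_j)f$.
\end{lem}
\begin{proof}
Let $\psi(x)=\Psi_z(x)u$ on all of $\bbZ^N$. It solves the eigenvalue equation without the interaction term. If $x_j=x_{j+1}$, then $\pi(s_j)\psi(x)=\psi(x)$ and
\begin{equation}\label{eq:bc}
\pi(s_j)\bigl(\psi(x+e_{j+1})+\psi(x-e_j)\bigr)+U\psi(x)=\psi(x+e_j)+\psi(x-e_{j+1}).
\end{equation}
To see this, combine the terms $w$ and $s_jw$, and use that $Y_j(t)$ equals $(t-U)/(t+U)$ where $\pi(s_j)=1$ and equals $-1$ where $\pi(s_j)=-1$. The first relation shows that $f$ exists. If $x\in X_N$ has no three equal coordinates, its neighbours outside $X_N$ are the points $x+e_j$ and $x-e_{j+1}$ with $x_j=x_{j+1}$, so \eqref{eq:bc} gives the equation at $x$. At the other points of $X_N$ every equivariant function vanishes by \eqref{eq:pauli}.
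\end{proof}

\subsection{Strings}\label{subsec:strings}
Let $m\geq1$ and $\Lambda\in\bbR$. Put
\[
\alpha=\tfrac12mU+\ii\Lambda,\qquad \beta=\alpha-mU=-\bar\alpha,\qquad \zeta=z_+(\alpha)=q^{-1/2}e^{\ii\theta},
\]
where $0<q<1$ and $|\theta|<\pi/2$. Thus
\begin{equation}\label{eq:ellipse}
(q^{-1/2}-q^{1/2})\cos\theta=\tfrac12mU,\qquad (q^{-1/2}+q^{1/2})\sin\theta=\Lambda .
\end{equation}
For $0<k<m$ let $\zeta_k',\zeta_k''$ be the two points of rapidity $\alpha-kU$, in either order. The $k$-$\Lambda$ string is the $2m$-tuple
\begin{equation}\label{eq:string}
\bigl(z_+(\alpha),\,\zeta_1',\zeta_1'',\dots,\zeta_{m-1}',\zeta_{m-1}'',\,z_-(\beta)\bigr).
\end{equation}
Its last entry is $1/\bar\zeta$. The level curves of $|z_+|$ are ellipses with foci $\pm2\ii$, and $\alpha,\beta$ lie on the same one. Hence
\begin{equation}\label{eq:inside}
|\zeta_k'|,\ |\zeta_k''|<|\zeta|.
\end{equation}
The product of the entries of \eqref{eq:string} is $e^{\ii p}$ with $p=(m-1)\pi+2\theta$, and the sum of their values under $\varepsilon$ is $2\re r(\alpha)$. By \eqref{eq:ellipse}, \eqref{eq:disp}, and $d\log\zeta=\ii\,d\Lambda/r(\alpha)$,
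\begin{equation}\label{eq:jac}
2\re r(\alpha)=mU\,\frac{1+q}{1-q}=E_m(p),\qquad
\frac{dp}{d\Lambda}=\frac{E_m(p)}{|r(\alpha)|^2}.
\end{equation}
So $\Lambda\mapsto p$ is a diffeomorphism of $\bbR$ onto $\bbR/2\pi\bbZ$ minus the point $m\pi$. We denote \eqref{eq:string} by $z(m,p)$ and put
\begin{gather*}
n_m=2m,\qquad V_m=\bbC\,\sigma^{\otimes m},\qquad
\kappa_m=2^mU^{2m-1}\,m!\,(m-1)!,\\
\nu(m,p)=\Bigl(\frac{\kappa_m}{E_m(p)}\Bigr)^{1/2}\prod_{k=1}^{m-1}(\zeta_k''-\zeta_k')^{-1}.
\end{gather*}
An unbound electron is given the label $m=0$, with
\[
z(0,p)=e^{\ii p},\quad n_0=1,\quad V_0=\bbC^2,\quad E_0(p)=2\cos p,\quad \nu(0,p)=1.
\]

We call $(m,p)\in\bbN\times\bbR/2\pi\bbZ$ a cluster. Let $\Xi$ be the set of sequences $\xi=(\xi_1,\dots,\xi_\ell)$ of clusters $\xi_i=(m_i,p_i)$ with $\sum_in_{m_i}=N$, of any length $\ell=\ell(\xi)$. It is a finite disjoint union of tori, with the measure $d\xi=\prod_i dp_i/2\pi$. We call $\xi$ generic if all $z(\xi_i)$ and $\nu(\xi_i)$ are defined and rapidities from different clusters have different imaginary parts. The generic points form an open set of full measure. For generic $\xi$ let $z(\xi)$ be the concatenation of the $z(\xi_i)$, put $V_\xi=V_{m_1}\otimes\dots\otimes V_{m_\ell}\subset V$, and define
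\[
\phi_\xi(x)=\nu(\xi_1)\cdots\nu(\xi_\ell)\,\Psi_{z(\xi)}(x)|_{V_\xi}\in\operatorname{Hom}(V_\xi,V)\qquad(x\in X_N).
\]
By \eqref{eq:skew} this does not depend on the order of $\zeta_k',\zeta_k''$. By Lemma~\ref{lem:eigen} it is an eigenfunction of $H$ with the real eigenvalue $E(\xi)=\sum_iE_{m_i}(p_i)$.

\begin{lem}\label{lem:order}
Let $\xi$ be generic and $z=z(\xi)$. If $c_w(\lambda)|_{V_\xi}\neq0$, then $w(i)<w(j)$ whenever the places $i,j$ belong to the same string and $\re\lambda_i>\re\lambda_j$.
\end{lem}
\begin{proof}
It suffices to treat the case $\lambda_i=\lambda_j+U$. By \eqref{eq:wall} we may interchange two places of equal rapidity, so we may assume that $i,j$ are the places $2k-1,2k$ of the string. Then $\pi(s_i)=1$ on $V_\xi$, and \eqref{eq:kill} applies.
\end{proof}

Let $\omega_d=(z_+^d-z_-^d)/(z_+-z_-)$. It is a polynomial in $\lambda$, and $\omega_0=0$.

\begin{lem}\label{lem:bound}
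Let $N=2m$. Then $\phi_{(m,p)}(x)$ is multiplication by
\[
\chi_{m,p}(x)=\Bigl(\frac{\kappa_m}{E_m(p)}\Bigr)^{1/2}\zeta^{x_1}\,\bar\zeta^{\,-x_{2m}}
\prod_{k=1}^{m-1}(-1)^{x_{2k}}\,\omega_{x_{2k+1}-x_{2k}}(\alpha-kU),
\]
and $\sum_{x\in X_{2m},\,x_1=0}|\chi_{m,p}(x)|^2/\#W_x=1$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:order} only $w\in\langle s_2,s_4,\dots,s_{2m-2}\rangle$ contribute, and for these $c_w=\operatorname{sgn}w$ by \eqref{eq:wall}. This gives the formula. The sum factors over the gaps $x_{j+1}-x_j$. Each of the $m$ gaps with $j$ odd contributes $\frac12+\frac q{1-q}=\frac{1+q}{2(1-q)}$. For $\lambda=a+\ii\Lambda$ with $a=\frac12mU-kU$, summing four geometric series gives
\[
\sum_{d\geq0}|\omega_d(\lambda)|^2q^d=\frac{q^{-1}-q}{b^2-4-a^2(b+2)-\Lambda^2(b-2)},\qquad b=q+q^{-1}.
\]
By \eqref{eq:ellipse} the denominator is $(b+2)(\frac14m^2U^2-a^2)$. So the gap with $j=2k$ contributes $(1-q)/\bigl((1+q)k(m-k)U^2\bigr)$. By \eqref{eq:jac} the product of all contributions is $E_m(p)/\kappa_m$.
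\end{proof}

We also put $\chi_{0,p}(x)=e^{\ii px}$.

\subsection{Bethe transform}\label{subsec:transform}
For $f\in\cH_N$ of finite support define
\[
f^\wedge(\xi)=\sum_{x\in X_N}\frac{\phi_\xi(x)^*f(x)}{\#W_x}\in V_\xi .
\]
Then $(Hf)^\wedge=E f^\wedge$.

Let $\xi'$ be obtained from a generic $\xi$ by interchanging $\xi_i$ and $\xi_{i+1}$, and let $w$ be the corresponding interchange of blocks. If both clusters are electrons, $c_w(\lambda)$ is a factor $Y_j(t)$ with $t\in\ii\bbR$, which is unitary. If $\xi_i$ is a string with ends $\alpha,\beta$, repeated use of Lemma~\ref{lem:fusion} gives
\begin{equation}\label{eq:smat}
c_w(\lambda)|_{V_\xi}=\prod_{\mu}\frac{\beta-\mu}{\alpha-\mu}\;\pi(w)|_{V_\xi},
\end{equation}
where $\mu$ runs over the rapidities of the entries of $z(\xi_{i+1})$. These are permuted by $\mu\mapsto-\bar\mu$, so the scalar has modulus one. The remaining case is inverse to this one. Hence for every rearrangement $\xi'$ of $\xi$, the corresponding $c_w(\lambda)$ restricts to a unitary map $S(\xi',\xi):V_\xi\to V_{\xi'}$, which is a product of two-cluster factors (cf.\ \cite{MG}). By \eqref{eq:fe},
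\begin{equation}\label{eq:sym}
\phi_\xi=\phi_{\xi'}S(\xi',\xi),\qquad f^\wedge(\xi')=S(\xi',\xi)f^\wedge(\xi).
\end{equation}
In particular, $\phi_\xi(x)\phi_\xi(y)^*$ does not depend on the order of the clusters.

\section{Residue calculus}

\subsection{Two residue identities}
Fix $\delta>0$ so small that $|\re\lambda(z)|<U/4$ on the annulus $A=\{e^{-2\delta}<|z|<e^{2\delta}\}$. Let $\gamma$ be the image of the circle $|z|=e^\delta$, a thin ellipse around $I$. Closed contours are oriented counterclockwise and vertical lines upwards. We write $[d\lambda]=\prod_jd\lambda_j/2\pi\ii$ and $d^\times z=\prod_jdz_j/2\pi\ii z_j$. For any number of variables put
\[
D(\lambda)=\prod_{i\neq j}\frac{\lambda_i-\lambda_j}{\lambda_i-\lambda_j+U}.
\]

We write $\bsm\models M$ if $\bsm=(m_1,\dots,m_\ell)$ is a sequence of positive integers with sum $M$, and $\ell$ always denotes its length. For $\beta\in\bbC^\ell$ put $\alpha_i=\beta_i+m_iU$. Let $\beta\circ\bsm\in\bbC^M$ be the concatenation of the segments $(\alpha_i-U,\alpha_i-2U,\dots,\beta_i)$. The operation $\Res_\bsm$ multiplies a function of $M$ variables by $\lambda_j-\lambda_{j+1}-U$ for all $j,j+1$ in a common segment, and then restricts it to $\lambda=\beta\circ\bsm$. Telescoping and Cauchy's determinant formula give
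\begin{equation}\label{eq:cauchy}
\begin{split}
D_\bsm(\beta):=\Res_\bsm D
&=\frac{U^{M-\ell}}{m_1\cdots m_\ell}\prod_{i<j}\frac{(\alpha_i-\alpha_j)(\beta_i-\beta_j)}{(\alpha_i-\beta_j)(\beta_i-\alpha_j)}\\
&=U^M\det\Bigl(\frac1{\alpha_i-\beta_j}\Bigr)_{i,j=1}^\ell .
\end{split}
\end{equation}

The first identity is a rational form of \cite[Proposition~3.2.1]{BC} (see also \cite{HO,BBC}). We recall its proof.

\begin{lem}\label{lem:A}
Let $F$ be symmetric and holomorphic on $(\bbC\setminus I)^N$. Let $\Gamma_1,\dots,\Gamma_N$ be ellipses around $I$ such that $\Gamma_j$ encloses $\Gamma_i+U$ for $i<j$. Then
\[
\frac1{N!}\oint_{\Gamma_1\times\dots\times\Gamma_N}\prod_{i<j}\frac{\lambda_j-\lambda_i}{\lambda_j-\lambda_i-U}\,F(\lambda)\,[d\lambda]
=\sum_{\bsm\models N}\frac1{\ell!}\oint_{\gamma^\ell}D_\bsm(\beta)F(\beta\circ\bsm)\,[d\beta].
\]
\end{lem}
\begin{proof}
The case $N=1$ is clear. The integral in $\lambda_N$ over a large contour is a symmetric holomorphic function of the other variables, and we apply the induction hypothesis to it. On a configuration of segments, the factors containing $\lambda_N$ reduce to $\prod_k(\lambda_N-\beta_k)/(\lambda_N-\alpha_k)$. Shrink the contour of $\lambda_N$ to $\gamma$. The residue at $\alpha_k$ lengthens the $k$-th segment, and the integral over $\gamma$ adds a segment of length one. So a configuration with $\bsm\models N$ arises once for each of its segments. By \eqref{eq:cauchy}, the $j$-th segment gives the weight
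\[
D_\bsm(\beta)\,m_j\prod_{k\neq j}\frac{\alpha_j-\beta_k}{\alpha_j-\alpha_k}
=\frac{D_\bsm(\beta)}U\Res_{t=\alpha_j}\prod_{k}\frac{t-\beta_k}{t-\alpha_k},
\]
which is regular on $\gamma^\ell$. The sum of these residues is $\sum_k(\alpha_k-\beta_k)=NU$.
\end{proof}

The second identity moves the contour outwards. Put $\Omega=\bbC\setminus(I\cup(I-U))$, $\widehat\Omega=\Omega\cup\{\infty\}$, and $L=-\frac12U+\ii\bbR$.

\begin{lem}\label{lem:B}
Let $G(\eta)$ be symmetric and holomorphic on $\widehat\Omega^M$, and suppose that it vanishes at least to second order along each divisor $\eta_j=\infty$. Then
\[
\frac1{M!}\oint_{\gamma^M}D(\eta)G(\eta)\,[d\eta]
=(-1)^M\sum_{\bsm\models M}\frac1{\ell!}\int_{L^\ell}D_\bsm(\beta)G(\beta\circ\bsm)\,[d\beta].
\]
\end{lem}
\begin{proof}
Apply Cauchy's formula to $\eta_1\cdots\eta_MG(\eta)$, with very thin loops around the two slits. It writes $G$ as a superposition of products $\prod_j\eta_j^{-1}(\eta_j-\tau_j)^{-1}$ with $\tau_j$ on the loops. By symmetrization and polarization we may thus assume $G=\prod_jg(\eta_j)$, where $g$ is rational, is $O(\eta^{-2})$ at infinity, and has its poles inside $\gamma$ or near $I-U$. Put $g_m(\beta)=\prod_{k=0}^{m-1}g(\beta+kU)$ and
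\[
T_k=\oint_{\gamma^k}\prod_{i\in\bbZ/k\bbZ}\frac{U g(\eta_i)}{\eta_i+U-\eta_{i+1}}\,[d\eta].
\]
Let $L'=\frac14U+\ii\bbR$. The distance between $L$ and $L'$ is less than $U$, so we may replace each $\gamma$ by $L'-L$ and expand. The term with all variables on $L'$ is zero, as we see by translating them together to the right.

In any other term, take $\eta_i\in L$ and let $\eta_{i+1},\dots,\eta_{i+m-1}$ be the maximal run of variables on $L'$ following it. We integrate these in turn, closing the contour to the right. Each time there is just one pole, and the effect is to set $\eta_{i+j}=\eta_i+jU$ and to delete the vanishing denominator. A subset of $\bbZ/k\bbZ$ with one marked element is the same thing as an element of $\bbZ/k\bbZ$ together with some $\bsm\models k$. Therefore
\[
\frac{T_k}k=\sum_{\bsm\models k}\frac{(-1)^\ell}\ell\int_{L^\ell}\prod_{i\in\bbZ/\ell\bbZ}\frac{U^{m_i}g_{m_i}(\beta_i)}{\alpha_i-\beta_{i+1}}\,[d\beta].
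\]
Now consider the formal power series $\exp\bigl(-\sum_k(-t)^kT_k/k\bigr)$. By the cycle expansion of determinants, it is the Fredholm series $\sum_j\frac1{j!}\int\det(\cdot)_{j\times j}$ of the kernel $tUg(\eta)/(\eta+U-\eta')$ on $\gamma$. By the last display it is also the Fredholm series of the kernel
\[
\sum_{m\geq1}\frac{(-tU)^mg_m(\beta)}{\beta+mU-\beta'}
\]
on $L$. Compare the coefficients of $t^M$ and use \eqref{eq:cauchy}.
\end{proof}

\subsection{The kernel and its singularities}
Fix $x,y\in X_N$ and put
\[
K(z)=\Psi_z(x)\widetilde\Psi_z(y),\qquad \varDelta(z)=\prod_{i<j}(z_i-z_j).
\]

\begin{lem}\label{lem:K}
We have $K(z)=P(z)\varDelta(z)^2\prod_{i\neq j}(\lambda_i-\lambda_j+U)^{-1}$, where $P$ is a symmetric $\operatorname{End}V$-valued Laurent polynomial. Moreover, $P(z)=0$ whenever $\lambda_i=\lambda_j+U=\lambda_k+2U$ for some $i,j,k$.
\end{lem}
\begin{proof}
By \eqref{eq:fe}, $K$ is symmetric. By the product formula for $c_w$, the function $K\prod_{i\neq j}(\lambda_i-\lambda_j+U)$ is a Laurent polynomial. It vanishes for $z_1=z_2$ by \eqref{eq:skew}, so by symmetry it is divisible by $\varDelta^2$.

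Write $K=\Psi_z(x)c_v(\lambda)^{-1}\widetilde\Psi_{vz}(y)$ with $v=s_1s_2s_1$. The outer factors are regular at generic points of $\lambda_1=\lambda_2+U=\lambda_3+2U$. There the product of the numerators of the three factors of $c_v(\lambda)^{-1}$ is a multiple of
\[
\pi\bigl((1+s_1)(1+2s_2)(1+s_1)\bigr)=2\sum_{w\in\langle s_1,s_2\rangle}\pi(w)=0.\qedhere
\]
\end{proof}

Let $N=2M+n$. The curve $\cC=\{(a,b)\in(\bbC^\times)^2\mid\lambda(a)=\lambda(b)+U\}$ is smooth, since the critical values $\pm2\ii$ of $\lambda$ do not differ by $U$. We call its points pairs. We write a point of $\cC^M\times(\bbC^\times)^n$ as
\[
z=(a_1,b_1,\dots,a_M,b_M,u_1,\dots,u_n),\qquad \eta_j=\lambda(b_j),\quad\mu_k=\lambda(u_k).
\]
Let $K_M$ be the restriction of $K\prod_{j=1}^M(\lambda_{2j-1}-\lambda_{2j}-U)$ to this manifold.

\begin{lem}\label{lem:KM}
There is a holomorphic function $h$ on $\cC^M\times(\bbC^\times)^n$ such that
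\begin{align*}
K_M=h\,\varDelta(z)^2\prod_{k\neq l}\frac1{\mu_k-\mu_l+U}&\prod_{j,k}\frac1{(\eta_j+U-\mu_k)(\eta_j-\mu_k)}\\
\times&\prod_{i<j}\frac1{(\eta_i-\eta_j)^2((\eta_i-\eta_j)^2-U^2)}.
\end{align*}
\end{lem}
\begin{proof}
Consider the denominator in Lemma~\ref{lem:K}, up to constants. A pair and an electron contribute $(t+2U)(t+U)t(t-U)$ with $t=\eta_j-\mu_k$. Two pairs contribute $t^2(t^2-U^2)^2(t^2-4U^2)$ with $t=\eta_i-\eta_j$. The function $P$ vanishes for $t=-2U,U$ in the first case and for $t=\pm U,\pm2U$ in the second. These equations define reduced hypersurfaces without common components, so $P$ is divisible by their product.
\end{proof}

Let $\mathsf e$ be the orthogonal projection of $V$ onto $\sigma^{\otimes M}\otimes(\bbC^2)^{\otimes n}$.

\begin{lem}\label{lem:factor}
Let $\bsm\models M$, and divide the $M$ pairs into consecutive groups of sizes $m_1,\dots,m_\ell$. Let $v\in W$ reverse the $2m_i$ places of each group and fix the last $n$ places. Then
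\[
K_M=(2U)^M\prod_{\substack{i<j\\ \text{in one group}}}\frac{\eta_i-\eta_j+U}{\eta_i-\eta_j-U}\;\Psi_z(x)\,\mathsf e\,\widetilde\Psi_{vz}(y).
\]
\end{lem}
\begin{proof}
Write $v=v_1v_2$, where $v_1=s_1s_3\cdots s_{2M-1}$ and $v_2$ reverses the order of the pairs in each group. Then
\[
K=\Psi_z(x)\,c_{v_2}(\lambda)^{-1}c_{v_1}(v_2\lambda)^{-1}\,\widetilde\Psi_{vz}(y).
\]
At a generic point of $\cC^M\times(\bbC^\times)^n$ only $c_{v_1}(v_2\lambda)^{-1}$ is singular. The residue of $Y_j(t)^{-1}$ at $t=U$ is $U(1+\pi(s_j))$, so this factor gives $(2U)^M\mathsf e$. By Lemma~\ref{lem:fusion}, used twice, passing the $j$-th pair to the left of the $i$-th acts on the range of $\mathsf e$ by the scalar $(\eta_i-\eta_j-U)/(\eta_i-\eta_j+U)$. This evaluates $c_{v_2}(\lambda)^{-1}\mathsf e$.
\end{proof}

\subsection{From electrons to pairs}
For large $R$ define
\[
Q(x,y)=\frac1{N!}\oint_{|z_j|=R^j}\prod_{i<j}\Bigl(1+\frac U{\lambda_j-\lambda_i}\Bigr)K(z)\,d^\times z .
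\]
Replace $z$ by $tz$ with $t\geq1$, which does not change the integral. As $t\to\infty$, $c_w(\lambda)$ tends to $\pi(w)$ uniformly, and the integrand becomes
\[
t^{\langle x\rangle-\langle y\rangle}\Bigl(\sum_{v,w\in W}(vz)^x(wz)^{-y}\pi(vw^{-1})+O(t^{-1})\Bigr).
\]
Hence
\begin{equation}\label{eq:half}
Q(x,y)=\delta_{xy}\sum_{w\in W_x}\pi(w)\qquad\text{if }\langle x\rangle\leq\langle y\rangle .
\end{equation}
The restriction on $x,y$ will be removed by a symmetry which appears after the contour shift, in the spirit of \cite{R,BS}. In what follows $x,y\in X_N$ are arbitrary.

By Lemma~\ref{lem:K}, the function
\[
F(\lambda)=\frac{K(z_+(\lambda_1),\dots,z_+(\lambda_N))}{D(\lambda)\,r(\lambda_1)\cdots r(\lambda_N)}
\]
is symmetric and holomorphic on $(\bbC\setminus I)^N$, and $F(\beta\circ\bsm)=0$ if some $m_i\geq3$. The left hand side of Lemma~\ref{lem:A} for this $F$ is $Q(x,y)$. Returning to the variables $z$ on the right hand side, we obtain
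\begin{equation}\label{eq:Q1}
Q(x,y)=\sum_{2M+n=N}\frac1{M!\,n!}\oint_{|u_k|=e^\delta}\oint_{|b_j|=e^\delta}\frac{K_M}{\prod_j\varepsilon(a_j)}\,d^\times b\,d^\times u,
\end{equation}
where $a_j=z_+(\lambda(b_j)+U)$. Here both members of a pair lie outside the unit circle, whereas in a bound state the second lies inside.

\begin{lem}\label{lem:sheet}
Each integral in \eqref{eq:Q1} is unchanged if the contours are replaced by $|u_k|=1$ and $|b_j|=e^{-\delta}$.
\end{lem}
\begin{proof}
For $b\in A^M$ the quotients $(a_i-a_j)/(\eta_i-\eta_j)$ are holomorphic. Also $\eta_j-\mu_k=(b_j-u_k)(1+b_j^{-1}u_k^{-1})$. So by Lemma~\ref{lem:KM} the integrand is a holomorphic function on $A^{M+n}$ times
\[
\prod_{k<l}(u_k-u_l)^2\prod_{j,k}(1+b_ju_k)^{-1}.
\]
We can move all $u_k$ to $\bbT$ without meeting a pole. Then we move $b_1,\dots,b_M$ in turn. The variable $b_j$ crosses the poles $b_j=-1/u_k$. Owing to the factors $(u_k-u_l)^2$, the residue at each of them is continuous on the remaining contours. We show that its integral over $u_k$ vanishes.

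The function
\[
K'=K\,(\lambda(a_j)-\lambda(u_k)-U)\prod_{i=1}^M(\lambda(a_i)-\lambda(b_i)-U)
\]
on $(\bbC^\times)^N$ is symmetric in $b_j$ and $u_k$. It is regular at generic points of the locus $b_j=-1/u_k$ in $\cC^M\times(\bbC^\times)^n$, and $K_M=K'/(\eta_j-\mu_k)$. Since $db_j/b_j=d\eta_j/\varepsilon(b_j)$, the residue is the restriction to this locus of
\[
-\frac{K'}{\varepsilon(u_k)\prod_i\varepsilon(a_i)}.
\]
On the locus, the substitution $u_k\mapsto-1/u_k$ interchanges $b_j$ and $u_k$ and fixes every $a_i$. It therefore preserves $K'$, while it changes the sign of $\varepsilon(u_k)$. As it preserves the Haar measure of $\bbT$, the integral is zero.
\end{proof}

\subsection{From pairs to strings}
We now put $(a_j,b_j)=(z_+(\eta_j+U),z_-(\eta_j))$ with $\eta_j\in\Omega$, and define
\[
G(\eta;u)=\frac{K_M}{D(\eta)\prod_jr(\eta_j+U)r(\eta_j)}.
\]
This function is symmetric in $\eta$ and meromorphic on $\widehat\Omega^M\times A^n$. When $\eta_j$ runs through $\gamma$, the point $b_j$ runs clockwise through $|b_j|=e^{-\delta}$, and $db_j/b_j=-d\eta_j/r(\eta_j)$. So Lemma~\ref{lem:sheet} gives
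\begin{equation}\label{eq:Q2}
Q(x,y)=\sum_{2M+n=N}\frac1{M!\,n!}\int_{\bbT^n}\oint_{\gamma^M}D(\eta)G(\eta;u)\,[d\eta]\,d^\times u .
\end{equation}
In Lemma~\ref{lem:KM}, $\varDelta(z)^2$ contains $(a_i-a_j)^2(b_i-b_j)^2$, which is now divisible by $(\eta_i-\eta_j)^4$. Hence
\begin{equation}\label{eq:G}
G(\eta;u)=G_0(\eta;u)\prod_{j,k}\frac{(a_j-u_k)^2(b_j-u_k)^2}{(\eta_j+U-\mu_k)(\eta_j-\mu_k)}
\end{equation}
with $G_0$ holomorphic on $\Omega^M\times A^n$. Below we use the fact that the polar set of a meromorphic function is a hypersurface, so that regularity can be tested at generic points of hypersurfaces.

\begin{lem}\label{lem:infty}
The function $G$ is holomorphic at every point of $\widehat\Omega^M\times A^n$ where no $\mu_k$ equals any $\eta_j$ or $\eta_j+U$. It vanishes at least to second order along $\eta_j=\infty$.
\end{lem}
\begin{proof}
We have $r(\eta)\sim\eta$ at infinity. By \eqref{eq:G} it therefore suffices to show that $K_M$ is bounded near a generic point of $\eta_j=\infty$. Apply Lemma~\ref{lem:factor} with $\bsm=(1,\dots,1)$. By \eqref{eq:kill}, only terms with $w(2j-1)<w(2j)$ occur in $\Psi_z(x)\mathsf e$. Their coefficients are bounded, and
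\[
a_j^{x_{w(2j-1)}}b_j^{x_{w(2j)}}=O\bigl(|\eta_j|^{x_{w(2j-1)}-x_{w(2j)}}\bigr)=O(1)
\]
because $x\in X_N$. The factor $\mathsf e\widetilde\Psi_{vz}(y)$ is the adjoint of $\Psi_{(vz)^\dagger}(y)\mathsf e$. By \eqref{eq:real}, $(vz)^\dagger$ has the same form as $z$ with $\eta_j$ replaced by $-\bar\eta_j-U$. So this factor is bounded as well.
\end{proof}

For $u\in\bbT^n$ we have $\mu_k\in I$. Thus Lemma~\ref{lem:B} applies to \eqref{eq:Q2} and yields
\begin{equation}\label{eq:Q3}
Q(x,y)=\sum_{2M+n=N}\ \sum_{\bsm\models M}\frac{(-1)^M}{\ell!\,n!}\int_{\bbT^n}\int_{L^\ell}D_\bsm(\beta)\,G(\beta\circ\bsm;u)\,[d\beta]\,d^\times u .
\end{equation}
For $\eta=\beta\circ\bsm$, the $i$-th group of pairs has the form \eqref{eq:string}, with ends $\alpha_i,\beta_i$ and with $\zeta_k'=z_-(\alpha_i-kU)$, $\zeta_k''=z_+(\alpha_i-kU)$. It remains to move $\beta_i$ to the line $\re\beta_i=-\frac12m_iU$. On the way the inner rapidities $\alpha_i-kU$ $(0<k<m_i)$ may meet the slit $I$, and with it the rapidities $\mu_k$. The next lemma shows that this causes no singularity. For large $R$ put
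\[
B_i=\{\beta\mid-m_iU+\tfrac14U<\re\beta<-\tfrac14U\}\cup\{\beta\mid|\beta|>R\}\cup\{\infty\}.
\]

\begin{lem}\label{lem:center}
The function $G(\beta\circ\bsm;u)$ extends holomorphically to $\prod_iB_i\times A^n$ and vanishes at least to second order along $\beta_i=\infty$. Let $\re\beta_i=-\frac12m_iU$ and $u\in\bbT^n$, and let $\xi$ consist of the corresponding strings $(m_i,p_i)$ followed by the electrons $u_k$. If $\xi$ is generic, then
\begin{equation}\label{eq:pos}
(-1)^MD_\bsm(\beta)\,G(\beta\circ\bsm;u)=\prod_{i=1}^\ell\frac{E_{m_i}(p_i)}{|r(\alpha_i)|^2}\;\phi_\xi(x)\phi_\xi(y)^* .
\end{equation}
\end{lem}
\begin{proof}
Apply $\Res_\bsm$ in the variables $\eta$ to Lemma~\ref{lem:factor}. Within a group the real parts of the rapidities weakly decrease in $z$ and weakly increase in $vz$. So $\Psi_z$ and $\widetilde\Psi_{vz}$ are regular at generic points of $\eta=\beta\circ\bsm$. The residue of the scalar factor of a group of size $m$ is
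\[
(2U)^{m}(2U)^{m-1}\prod_{d=2}^{m-1}\Bigl(\frac{d+1}{d-1}\Bigr)^{m-d}=\kappa_m .
\]
Put $\varrho=\prod_i\prod_{0<k<m_i}r(\alpha_i-kU)$, $\Phi_\beta=\varrho^{-1}\Psi_z\mathsf e$, and $\widetilde\Phi_\beta=\varrho^{-1}\mathsf e\widetilde\Psi_{vz}$. Then
\begin{equation}\label{eq:J}
D_\bsm(\beta)\,G(\beta\circ\bsm;u)=\prod_{i=1}^\ell\frac{\kappa_{m_i}}{r(\alpha_i)r(\beta_i)}\;\Phi_\beta(x)\widetilde\Phi_\beta(y).
\end{equation}

By \eqref{eq:skew}, $\Psi_z$ and $\widetilde\Psi_{vz}$ are skew in the two entries $z_\pm$ belonging to each inner rapidity. A skew Laurent polynomial in $z_+,z_-$ is $r$ times a polynomial in the rapidity. Hence $\Phi_\beta$, $\widetilde\Phi_\beta$, and $G(\beta\circ\bsm;u)$ extend meromorphically to $\prod_iB_i\times A^n$. Their poles can only lie on the hypersurfaces
\[
\beta_i-\beta_j\in U\bbZ,\qquad \beta_i-\mu_k\in U\bbZ,\qquad \beta_i=\infty .
\]
On a dense subset of each of these, no inner rapidity lies in $I$, so \eqref{eq:G} and Lemma~\ref{lem:infty} can be used there. Lemma~\ref{lem:infty} settles the case $\beta_i=\infty$. In \eqref{eq:G}, an inner rapidity $t$ occurs in two consecutive pairs and contributes
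\[
\frac{(z_+(t)-u_k)^2(z_-(t)-u_k)^2}{(t-\mu_k)^2}=u_k^2 .
\]
The remaining denominators $\alpha_i-\mu_k$ and $\beta_i-\mu_k$ do not vanish on $B_i\times A$. This proves the first assertion.

Let $u\in\bbT^n$ and $\beta_i'=-\bar\alpha_i$. By \eqref{eq:real}, $(vz)^\dagger$ is the point $z$ attached to $\beta'$. So \eqref{eq:fe} and \eqref{eq:real} give
\[
\widetilde\Phi_\beta(y)=(-1)^{M-\ell}\,\Phi_{\beta'}(y)^*,
\]
first when no inner rapidity lies in $I$ and then by continuity. If $\re\beta_i=-\frac12m_iU$, then $\beta'=\beta$ and $r(\alpha_i)r(\beta_i)=-|r(\alpha_i)|^2$. Now \eqref{eq:pos} follows from \eqref{eq:J} and the definition of $\phi_\xi$.
\end{proof}

\subsection{Inversion formula}
On the tube $-\frac12m_iU\leq\re\beta_i\leq-\frac12U$ we have $\re(\alpha_i-\beta_j)\geq U$. So $D_\bsm$ is holomorphic and bounded there by \eqref{eq:cauchy}. Each of these closed strips together with $\infty$ is compact in $B_i$. By Lemma~\ref{lem:center}, the integrand in \eqref{eq:Q3} is therefore holomorphic and $O(\prod_i(1+|\beta_i|)^{-2})$ on the tube, uniformly in $u\in\bbT^n$.

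We move each $\beta_i$ to $-\frac12m_iU+\ii\bbR$, insert \eqref{eq:pos}, and change variables by \eqref{eq:jac}. By \eqref{eq:sym} we may average over the $\binom{\ell+n}n$ ways of placing the electrons among the strings. The result is the absolutely convergent integral
\[
Q(x,y)=\int_\Xi\phi_\xi(x)\phi_\xi(y)^*\,\frac{d\xi}{\ell(\xi)!}\qquad(x,y\in X_N).
\]
It shows that $Q(x,y)=Q(y,x)^*$. Consequently \eqref{eq:half} holds for all $x,y\in X_N$, and we have proved the inversion formula.

\begin{thm}\label{thm:inv}
Let $N\geq1$ and $U>0$. For every $f\in\cH_N$ of finite support,
\[
f(x)=\int_\Xi\phi_\xi(x)f^\wedge(\xi)\,\frac{d\xi}{\ell(\xi)!}\quad(x\in X_N),\qquad
\|f\|^2=\int_\Xi|f^\wedge(\xi)|^2\,\frac{d\xi}{\ell(\xi)!}.
\]
\end{thm}

\section{Plancherel theorem and scattering}

\subsection{Notation and free motion}
The velocity of the cluster $(m,p)$ is $E_m'(p)$, a nonconstant real analytic function of $p$. Let $\Xi_+$ (resp.\ $\Xi_-$) be the set of $\xi\in\Xi$ whose velocities strictly increase (resp.\ decrease). Up to null sets, each is a fundamental domain for rearranging clusters. Let $\cL_\pm$ be the space of functions $g$ on $\Xi_\pm$ with $g(\xi)\in V_\xi$ that are square integrable for $d\xi$. By Theorem~\ref{thm:inv} and \eqref{eq:sym}, $f\mapsto f^\wedge|_{\Xi_\pm}$ extends to an isometry
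\[
\cF_\pm:\cH_N\to\cL_\pm,\qquad \cF_\pm H=E\,\cF_\pm .
\]

Suppose $g\in\cL_\pm$ is supported in the torus with labels $m_1,\dots,m_\ell$. Divide $\{1,\dots,N\}$ into consecutive blocks of sizes $n_{m_i}$, and let $W'\subset W$ be the subgroup preserving each block. For $x=(x^{(1)},\dots,x^{(\ell)})$ in $X'=\prod_iX_{n_{m_i}}$ put
\[
g^0(x)=\int\prod_{i=1}^\ell\chi_{m_i,p_i}(x^{(i)})\,g(\xi)\,d\xi .
\]
Translating $x^{(i)}$ by one site multiplies the $i$-th factor by $e^{\ii p_i}$. By Lemma~\ref{lem:bound} and Parseval's formula, $g^0$ thus defines an element of $\bigotimes_i\cH_{n_{m_i}}$ of norm $\|g\|$. Let $Jg\in\cH_N$ be its antisymmetrization,
\[
Jg(x)=\sum_w\pi(w)\,g^0(w^{-1}x)\qquad(x\in X_N),
\]
where $w$ runs over the permutations that increase on each block. By linearity we obtain a bounded operator $J:\cL_\pm\to\cH_N$. The state $Je^{-\ii tE}g$ describes electrons and bound clusters that move independently of each other.

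\subsection{Wave operators}
\begin{thm}\label{thm:main}
The transforms $\cF_\pm:\cH_N\to\cL_\pm$ are unitary and carry $H$ to multiplication by $E$. Moreover,
\begin{equation}\label{eq:wave}
\lim_{t\to\pm\infty}e^{\ii tH}Je^{-\ii tE}g=\cF_\pm^*g\qquad(g\in\cL_\pm).
\end{equation}
Thus the wave operators exist and map onto $\cH_N$. The scattering operator $\cF_+\cF_-^*$ sends $g$ to the function $\xi\mapsto S(\xi,\xi^{\mathrm{op}})g(\xi^{\mathrm{op}})$, where $\xi^{\mathrm{op}}$ is $\xi$ in reverse order.
\end{thm}
\begin{proof}
We treat $t\to+\infty$; the other case is the same with the order of the velocities reversed. Let $g$ be smooth and supported in a small closed box of generic points of $\Xi_+$. We take the box so small that $z(\xi)$ can be chosen smoothly on it, and that the velocity of the $i$-th cluster stays in the interior of a compact interval $C_i$, where $C_1<\dots<C_\ell$. Such $g$ span a dense subspace of $\cL_+$. Put $g_t=e^{-\ii tE}g$. For $x\in X_N$ we have $(e^{-\ii tH}\cF_+^*g)(x)=\sum_{w\in W}f_{w,t}(x)$, where
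\[
f_{w,t}(x)=\int e^{-\ii tE(\xi)}\,(wz(\xi))^x\,\prod_i\nu(\xi_i)\;c_w(\lambda)g(\xi)\,d\xi .
\]
For $w\in W'$ the operator $c_w$ is a tensor product over the blocks. Hence $g_t^0=\sum_{w\in W'}f_{w,t}$ on $X'$.

We estimate $f_{w,t}$ on $X_N$, and also on $X'$ if $w\in W'$. We may assume that $w$ has the property in Lemma~\ref{lem:order}. The $i$-th cluster occupies the sites $x_{w(j)}$ with $j$ in the $i$-th block. Let $y_i$ be the smallest of them, and let $d$ be the sum of the diameters of the clusters. The factor of $(wz)^x$ belonging to the $i$-th cluster is $e^{\ii p_iy_i}$ times one factor for each gap between its consecutive sites. That factor is the product of the entries to the right of the gap, raised to the length of the gap. By Lemma~\ref{lem:order} such a product has modulus $1/|\zeta|$, $|\zeta_k'/\zeta|$, or $|\zeta_k''/\zeta|$, which is less than $1$ by \eqref{eq:inside}. Thus
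\[
f_{w,t}(x)=\int\exp\Bigl(\ii\sum_i\bigl(p_iy_i-tE_{m_i}(p_i)\bigr)\Bigr)a_x(p)\,dp,
\]
where $a_x$ is supported in the box and each of its derivatives is $O(\tau^d)$ uniformly in $x$, for a fixed $\tau<1$. Integration by parts gives, for every $k$ and $t\geq1$,
\[
|f_{w,t}(x)|\leq \mathrm{const}_k\;\tau^d\prod_{i:\ y_i\notin tC_i}(t+|y_i|)^{-k}.
\]
The point $x$ is determined by the $y_i$ and the gaps. So the $\ell^2$ norm of $f_{w,t}$ outside the set
\[
\{x\mid d\leq\sqrt t,\ y_i\in tC_i\text{ for all }i\}
\]
tends to zero. On this set, for large $t$, every cluster lies strictly to the left of the next. This forces $w\in W'$ and $x\in X^\circ$, where $X^\circ\subset X_N$ is the set of points with strict inequalities between consecutive blocks.

It follows that $e^{-\ii tH}\cF_+^*g$ on $X_N$ and $g_t^0$ on $X'$ both differ by $o(1)$ from $g_t^0$ cut off to $X^\circ$. The same is then true of $Jg_t$, since in its definition $w^{-1}x\in X^\circ$ implies $w=e$. This proves \eqref{eq:wave} for our $g$, and hence for all $g$ by density.

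On $X^\circ$ the weights defining the norms of $\cH_N$ and $\bigotimes_i\cH_{n_{m_i}}$ agree. So for our $g$ we get $\|\cF_+^*g\|=\lim_{t\to\infty}\|g_t^0\|=\|g\|$. Since $\cF_+$ is an isometry, this means that $g$ lies in its range. The range is thus dense and closed, so $\cF_+$ is unitary. The last assertion follows from \eqref{eq:sym}.
\end{proof}

The operator $H$ commutes with translations. For $p\in\bbR/2\pi\bbZ$ let $H(p)$ be its fibre at total momentum $p$. It acts on the equivariant functions with $f(x+(1,\dots,1))=e^{\ii p}f(x)$ that are square summable modulo translations.

\begin{cor}\label{cor:main}
Let $U>0$.

{\rm(1)} On the Fock space $\bigoplus_N\cH_N$, the Hubbard Hamiltonian is unitarily equivalent to the Hamiltonian of free fermions of spin $\frac12$ with energy $E_0$ and free bosons with energies $E_m$ $(m\geq1)$.

{\rm(2)} For $N\geq1$ the spectrum of $H$ on $\cH_N$ is purely absolutely continuous and equals
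\[
\bigcup_{\substack{M,n\in\bbN\\2M+n=N}}\bigl[MU-2n,\ M\sqrt{U^2+16}+2n\bigr].
\]

{\rm(3)} Let $N\geq2$. For almost every $p$ the following holds. If $N$ is odd, $H(p)$ has no eigenvalue. If $N=2m$, its only eigenvalue is $E_m(p)$, which is simple, with eigenfunction $\chi_{m,p}\,\sigma^{\otimes m}$ on $X_N$. In both cases there is no singular continuous spectrum.
\end{cor}
\begin{proof}
Extend functions on $\Xi_+$ antisymmetrically in the electrons and symmetrically in the strings. This identifies $\cL_+$ with the subspace of the free Fock space on which $\sum_in_{m_i}=N$, and gives (1).

On each torus $E$ is real analytic and nonconstant, so multiplication by $E$ has absolutely continuous spectrum. The range of $E_m$ is $[mU,\sqrt{m^2U^2+16}]$ for $m\geq1$, and $\sqrt{m^2U^2+16}\leq m\sqrt{U^2+16}$. This gives (2).

The transform $\cF_+$ carries translation to multiplication by $e^{\ii\sum_ip_i}$. So for almost every $p$, $H(p)$ is equivalent to multiplication by $E$ on the part of $\Xi_+$ where $\sum_ip_i=p$. If $\ell\geq2$, then $E$ has no critical point there, because the velocities are distinct. The case $\ell=1$ occurs only for $N=2m$ and contributes one dimension. Together with Lemma~\ref{lem:bound} this gives (3).
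\end{proof}

The words ``almost every'' cannot be dropped from (3). For $N=2$ and $p=\pi$ the hopping term of $H(p)$ vanishes, and $0$ is an eigenvalue of infinite multiplicity.

\end{document}
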